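\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Gaps in microstate spaces]{Gaps in Microstate Spaces and Rigid Factors of Infinite Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every tuple of unitary matrices can be extended, by a number of
matrices independent of their size, to a tuple whose unitary orbit is
surrounded by a gap in its own microstate space. As a consequence, a separable
$\mathrm{II}_1$ factor $M$ with the first order theory of a matrix ultraproduct
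cannot be deformed: a continuous path of embeddings of $M$ into $M^\omega$ or
$M*L(\mathbb F_\infty)$ which starts at the inclusion consists of unitary
conjugates of the inclusion. We produce such a factor with infinite $1$-bounded
entropy. Its microstate spaces have parts of arbitrarily large free Hausdorff
dimension in which every connected component is close to a single unitary orbit.
\end{abstract}

\maketitle

\section{Introduction}

The microstates of a tuple in a tracial von Neumann algebra are the tuples of
matrices with nearly the same moments. Voiculescu \cite{V2,V3} measured their
size by the free entropy dimension $\delta_0$. Jung \cite{J1} proposed to study
them as fractals, introduced the free Hausdorff dimension
$\mathbb H\le\delta_0$, and asked what their geometry reveals about the algebra.

The dimension itself is now known to depend on the generators, because the free
group factors are all isomorphic \cite{O1,S}. The distinction between small and
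large microstate spaces survives. It is expressed by Jung's strong
$1$-boundedness \cite{J2}, or equivalently by the finiteness of Hayes's
$1$-bounded entropy $h(M)$ \cite{H}. The standard examples suggest that this is
also the distinction between rigid and deformable algebras. A free product has
large microstate spaces because one factor can be rotated continuously against
the other, and the same rotation deforms the algebra $M$ inside
$M*L(\mathbb Z)$. Property (T) makes the microstate spaces essentially discrete
modulo unitary conjugation \cite{JS}, and it forces $h(M)<\infty$ \cite{HJK}. Must
a factor with large microstate spaces therefore be deformable?

We show that the answer is no for deformations inside the ultrapower, which
include those inside $M*L(\mathbb F_\infty)$. The reason is a property of matrix
algebras (Theorem \ref{gap}). Given $n$ and $\epsilon$ there is a
$\delta<\epsilon$ such that \emph{every} $n$-tuple of large unitary matrices
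extends to a tuple $Z$, of length depending only on $n$ and $\epsilon$, with the
following property:
\begin{quote}
\emph{a tuple of matrices of the same size with nearly the same moments as $Z$
is either within $\epsilon\delta$ of the unitary orbit of $Z$ or farther than
$\delta$ from it.}
\end{quote}

This statement is first order, so it passes to all \emph{pseudomatricial}
$\mathrm{II}_1$ factors, those elementarily equivalent to an ultraproduct of
matrix algebras. We deduce (Theorem \ref{rigid}) that if $M$ is separable and
pseudomatricial and $M\subset P\subset M^\omega$, then the connected component
of the inclusion among all embeddings $M\to P$ is its unitary orbit. In
particular $M$ has only inner deformations in $M*L(\mathbb F_\infty)$, it is not
a free product of diffuse algebras, and every flow on $M$ is inner.

We then construct (Theorem \ref{large}) such a factor with $h(M)=\infty$. For
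every $n$ it has generators with $\mathbb H\ge n$, and the lower bound remains
valid if we keep only those connected components of the microstate spaces which
are arbitrarily close to a single unitary orbit. Thus, modulo conjugation, this
part of the microstate space is a Cantor set of dimension as large as we like.

The closest earlier results concern matrix ultraproducts. Jekel \cite{Je} showed
that they have infinite entropy, and the choice of a generic semicircular family
in Section 7 is a variant of his argument. Peterson \cite{P2} proved that free
group factors are not pseudomatricial, and Ando and Goldbring \cite{AG} proved
that matrix ultraproducts have trivial fundamental group. Theorem \ref{rigid}
gives another proof of Peterson's result, which applies equally to any factor
with an outer flow. We know of no earlier proof that a factor of infinite entropy
can be rigid in the above sense.

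The gap comes from spin glass theory. A rapidly oscillating Gaussian function in
high dimension resembles Derrida's random energy model \cite{D}, and its high
level sets break into small, well separated clusters \cite{EMS,GJK}. We build
such a function out of long words in a few unitaries, with Gaussian matrices as
coefficients. The difficulty is that the coefficients belong to the microstate,
so they can move and carry the clusters with them. We overcome it by making the
function far less sensitive to its coefficients than to its arguments. Two
independent families of coefficients can then be used to hold each other in place.

Two limitations should be stated. The gap concerns matrices of one size, whereas
property (T) concerns all bimodules, and we do not settle the question of
\cite{HJK} whether a property (T) factor can have $h>0$. Nor do we prove that our
factors are $L^2$-rigid in the sense of \cite{P1}.

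Section 2 fixes notation and lists the facts we quote. Section 3 compares random
words with the distance between unitary orbits. Section 4 constructs the Gaussian
function and Section 5 proves the gap theorem. Section 6 contains the rigidity
theorem and its corollaries. Section 7 treats dimension.

\section{Preliminaries}

Every von Neumann algebra carries a faithful normal tracial state $\tau$, and
embeddings are unital and preserve $\tau$. Separable means that the predual is
separable. We write $|x|_2=\tau(x^*x)^{1/2}$, and $\|x\|$ for the operator norm.
The $k\times k$ matrices, selfadjoint matrices and unitaries are $M_k$,
$M_k^{sa}$ and $U_k$. Throughout, $\omega$ is a free ultrafilter on $\mathbb N$.

For tuples $X=(x_j)$ and $Y=(y_j)$ of equal length put
\[
D(X,Y)=\max_j|x_j-y_j|_2,\qquad \Delta(X,Y)=\inf_u D(X,uYu^*),
\]
where $u$ runs over the unitaries of the ambient algebra. In a matrix
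ultraproduct the infimum is attained, and it equals the limit along $\omega$ of
the corresponding distances between representatives. For unitary tuples,
$\mu_m(X,Y)$ is the maximum of $|\tau(w(X))-\tau(w(Y))|$ over all $*$-monomials
$w$ of degree at most $m$.

For a selfadjoint tuple $Z$, the microstate space $\Gamma_R(Z;m,k,\gamma)$
consists of the tuples in $M_k^{sa}$ with norms at most $R$ whose moments of
degree at most $m$ are within $\gamma$ of those of $Z$. Let $H^s_\eta(\Gamma)$ be
the infimum of $\sum_i(\operatorname{diam}\theta_i)^s$ over countable covers of
$\Gamma$ by sets of diameter at most $\eta$ for the metric
$(\sum_j|x_j-y_j|_2^2)^{1/2}$. Following \cite{J1},
\[
\mathbb H^s(Z)=\sup_R\ \lim_{\eta\to0}\ \inf_{m,\gamma}\ \limsup_{k\to\infty}\
k^{-2}\log H^{sk^2}_\eta(\Gamma_R(Z;m,k,\gamma)).
\]
If $\mathbb H^s(Z)>-\infty$, then $s\le\mathbb H(Z)\le\delta_0(Z)$ \cite{J1}.

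We use the following standard facts \cite{Ve}. In a real normed space of
dimension $N$, an $\eta$-separated subset of a ball of radius $t$ has at most
$(1+2t/\eta)^N$ points. If the increments of one centered Gaussian process
dominate those of another in $L^2$, then so does its expected maximum
(Sudakov--Fernique). The expected maximum of $N$ independent standard Gaussians
is $(1+o(1))\sqrt{2\log N}$. A $1$-Lipschitz function of a standard Gaussian
vector has variance at most $1$.

A \emph{GUE matrix} is a centered Gaussian vector in $(M_k^{sa},|\cdot|_2)$ with
covariance $k^{-2}I$. A \emph{Ginibre matrix} is a centered Gaussian vector in
the real Hilbert space $(M_k,|\cdot|_2)$ with covariance $(2k^2)^{-1}I$. Both have
norm at most $3$ with probability tending to $1$ as $k\to\infty$. The density of a
GUE matrix $A$ is at most $(k^2/2\pi)^{k^2/2}$, and a ball of radius $t$ has
volume at most $(2\pi e t^2/k^2)^{k^2/2}$. Hence for every fixed $B\in M_k^{sa}$,
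\begin{equation}\label{ball}
\mathbb P(|A-B|_2\le t)\le(2t)^{k^2}.
\end{equation}

A pair of unitaries $e=(e_1,e_2)$ is \emph{expanding} in an algebra if every
$\xi$ in that algebra satisfies
\begin{equation}\label{exp}
|\xi-\tau(\xi)|_2^2\le 2\left(|[e_1,\xi]|_2^2+|[e_2,\xi]|_2^2\right).
\end{equation}
Hastings \cite{Ha} proved that for two independent Haar unitaries the norm of
$\frac14\sum_i(\Ad e_i+\Ad e_i^*)$ on the trace zero matrices converges in
probability to $\sqrt3/2$. As $\sqrt3/2<7/8$, there is an expanding pair in $M_k$
for all large $k$. If $e$ is expanding, $z$ is unitary and $\|x\|\le1$, then
\begin{equation}\label{align}
|zxz^*-x|_2\le2|z-\tau(z)|_2\le4D(e,zez^*).
\end{equation}

From the model theory of tracial von Neumann algebras \cite{FHS} we need
\L o\'s's theorem, which implies that $M\subset M^\omega$ is elementary, and the
fact that a countable subset of a $\mathrm{II}_1$ factor lies in a separable
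elementary subfactor. Formulas may quantify over unitaries, since a contraction
$x$ is within $|x^*x-1|_2$ of a unitary.

\section{Random Words and Unitary Orbits}

Evaluating a long random word on two tuples of unitaries tests whether the tuples
are close. We show that words of length $L$ resolve exactly the scale $L^{-1/2}$.
The first estimate below is the usual Markov type inequality for Hilbert space.
The second is close to Pisier's separation estimates for quantum expanders
\cite{Pi}.

Take an alphabet of $16$ letters, consisting of $t_1^{\pm1},\ldots,t_4^{\pm1}$
and eight further letters which all stand for the identity. Let $\mathcal W$ be
the set of words of length $L$, and let $q=16^L$ be their number. For
$T,T'\in U_k^4$ define
\[
\kappa(T,T')=\frac1q\sum_{w\in\mathcal W}\tau\big(w(T)w(T')^*\big).
\]

\begin{lemma}\label{words}
For all $T,T'\in U_k^4$ we have $0\le\kappa(T,T')\le1$ and
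\[
1-\kappa(T,T')\le\tfrac14L\,D(T,T')^2.
\]
If the first two entries of $T$ form an expanding pair, then
\[
\kappa(T,T')\le\exp\big(-L\,\Delta(T,T')^2/52^2\big).
\]
\end{lemma}

\begin{proof}
Write $T=(t_j)$ and $T'=(t_j')$. Define an operator on $(M_k,|\cdot|_2)$ by
\[
\Phi\xi=\frac12\xi+\frac1{16}\sum_{j=1}^4
\big(t_j\xi t_j'^*+t_j^*\xi t_j'\big).
\]
It is selfadjoint, $0\le\Phi\le1$, and
\[
\kappa(T,T')=\langle\Phi^L1,1\rangle,\qquad
\langle(1-\Phi)\xi,\xi\rangle=\frac1{16}\sum_{j=1}^4|t_j\xi-\xi t_j'|_2^2 .
\]
The first assertions follow because $1-x^L\le L(1-x)$ on $[0,1]$.

For the last one, let $1-\lambda$ be the largest eigenvalue of $\Phi$ and let
$\xi$ be a unit eigenvector. Then $|t_j\xi-\xi t_j'|_2\le4\sqrt\lambda$. Write
$\xi=bu$ with $b\ge0$ and $u$ unitary. For a selfadjoint matrix $A$ and any $B$,
diagonalizing $A$ shows that the commutator of $|A|$ with $B$ has
Hilbert--Schmidt norm at most that of $[A,B]$. Taking
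$A=\left(\begin{smallmatrix}0&\xi\\ \xi^*&0\end{smallmatrix}\right)$ and
$B=t_j\oplus t_j'$ gives
\[
|[t_j,b]|_2\le\sqrt2\,|t_j\xi-\xi t_j'|_2\le6\sqrt\lambda.
\]
By \eqref{exp}, $|b-\tau(b)|_2\le12\sqrt\lambda$. Since $|b|_2=1$, we also have
$0\le1-\tau(b)\le12\sqrt\lambda$. Therefore
$|\xi-u|_2=|b-1|_2\le24\sqrt\lambda$, and
$|t_ju-ut_j'|_2\le52\sqrt\lambda$ for each $j$. So
$\lambda\ge\Delta(T,T')^2/52^2$, while $\kappa(T,T')\le(1-\lambda)^L$.
\end{proof}

We also need many well separated unitaries.

\begin{lemma}\label{pack}
For all large $k$ and all $\sigma>0$, the group $U_k$ contains a
$\sigma$-separated set for $|\cdot|_2$ with at least $(16\sigma)^{-k^2}$ elements.
\end{lemma}

\begin{proof}
The set $\{A\in M_k^{sa}:\|A\|\le3\}$ has GUE probability at least $1/2$ for large
$k$. By \eqref{ball}, a maximal $4\sigma$-separated subset of it has at least
$\frac12(8\sigma)^{-k^2}$ elements. For $x,y\in[-3,3]$ we have
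$|\exp(ix/3)-\exp(iy/3)|\ge|x-y|/4$. Expanding in the spectral projections of $A$
and $B$ gives $|\exp(iA/3)-\exp(iB/3)|_2\ge|A-B|_2/4$ on this set.
\end{proof}

\section{Locking a Unitary}

In this section we construct a random trace polynomial in four unitaries. Three of
them are prescribed. We show that the fourth can be chosen so that the resulting
point is a high peak of the polynomial, with much lower values all around it.

\subsection{Keys and Energies}

Fix a large integer $L$ and put
\[
\ell=\log L,\qquad r=\lceil\sqrt L\,\rceil,\qquad
\rho_1=\frac{\ell}{\sqrt L},\qquad\rho_2=\frac{\ell^2}{\sqrt L}.
\]
In what follows $L$ exceeds an absolute constant and stays fixed, and
\emph{with high probability} means with probability tending to $1$ as
$k\to\infty$.

For $k\ge q$ let $k'=\lfloor k/q\rfloor$, and identify $\mathbb C^k$ with
$(\mathbb C^q\otimes\mathbb C^{k'})\oplus\mathbb C^{k-qk'}$. Index the diagonal
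matrix units $E_{ww}$ of $M_q$ by $w\in\mathcal W$ and set
$p_w=(E_{ww}\otimes1)\oplus0$. For $T\in U_k^4$ define an operator on
$(M_k,|\cdot|_2)$ by
\[
V_Tx=\sum_{w\in\mathcal W}p_w\,x\,w(T).
\]
Thus each block of rows of $x$ is multiplied by its own word. The summands are
orthogonal, so
\begin{equation}\label{V}
\|V_T\|\le1,\qquad\|V_T-V_{T'}\|\le L\max_j\|t_j-t_j'\|.
\end{equation}

\begin{definition}
A \emph{key} is a tuple $K=(g_1,\ldots,g_r,y_1,\ldots,y_r)$ of matrices in $M_k$
of norm at most $3$. Its \emph{energy} is the function on $U_k^4$ given by
\[
\mathcal E_K(T)=\frac1{\sqrt r}\sum_{i=1}^r\re\tau\big((V_Tg_i)\,y_i^*\big).
\]
We say that $K$ \emph{locks} $T$ if $\mathcal E_K(T')\le\mathcal E_K(T)-1$ for
every $T'$ in the set
\[
\mathcal A(T)=\{T'\in U_k^4:\ D(T,T')\le\rho_2,\ \Delta(T,T')\ge\rho_1\}.
\]
\end{definition}

By \eqref{V}, any two keys satisfy
\begin{equation}\label{keylip}
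|\mathcal E_K(T)-\mathcal E_{K'}(T)|\le6\sqrt r\,D(K,K').
\end{equation}
Since $\sqrt r\,\rho_2\to0$ as $L\to\infty$, moving the key by a distance of order
$\rho_2$ hardly changes the energy. This is why we distribute the $q$ words over
the rows of only $r$ matrices.

A \emph{random key} consists of $2r$ independent Ginibre matrices. It is a key
with high probability. Give $M_k^r$ the real inner product
$\langle x,x'\rangle=\sum_i\re\tau(x_ix_i'^*)$ with norm $|\cdot|$, and set
\[
f(T)=r^{-1/2}(V_Tg_1,\ldots,V_Tg_r),\qquad y=(y_1,\ldots,y_r).
\]
Then $\mathcal E_K(T)=\langle f(T),y\rangle$. For a key, $|f(T)|\le3$ and
$|y|\le3\sqrt r$.

Fix a maximal $L^{-3}$-separated set $\mathcal S\subset U_k^4$ for the norm
$\max_j\|t_j\|$. It has at most $(1+2L^3)^{8k^2}\le\exp(25\ell k^2)$ elements. By
\eqref{V}, for each $T$ there is a point $\widetilde T\in\mathcal S$ such that,
for every key,
\begin{equation}\label{round}
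|f(T)-f(\widetilde T)|\le3L^{-2},\qquad
|\mathcal E_K(T)-\mathcal E_K(\widetilde T)|\le9\sqrt r\,L^{-2}.
\end{equation}

\subsection{The Estimates}

The first lemma is of Johnson--Lindenstrauss type \cite{JL}. It says that $f$
reproduces the kernel $\kappa$ on all of $U_k^4$.

\begin{lemma}\label{JL}
For a random key, with high probability,
\[
|\langle f(T),f(T')\rangle-\kappa(T,T')|\le\ell^{-2}
\qquad\text{for all }T,T'\in U_k^4 .
\]
\end{lemma}

\begin{proof}
Fix $T$ and $T'$. Then
\[
\langle f(T),f(T')\rangle=\frac1r\sum_{i=1}^r\sum_{w\in\mathcal W}
\re\tau\big(p_w\,g_i\,w(T)w(T')^*g_i^*\big).
\]
Since $\mathbb E(g_iBg_i^*)=\tau(B)1$, the mean of this variable is
$(qk'/k)\kappa(T,T')$. By \eqref{V} it can be diagonalized as
$N^{-1}\sum_{j=1}^N\lambda_j\zeta_j^2$, where $N=2rk^2$, $|\lambda_j|\le1$, and
the $\zeta_j$ are independent standard Gaussians. We have
$\mathbb E\exp(s(\zeta_j^2-1))\le\exp(2s^2)$ for $|s|\le1/4$. So for $t\le1$ the
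probability of a deviation larger than $t$ is at most $2\exp(-Nt^2/8)$.

Take $t=\ell^{-2}/2$. The probability that some pair in $\mathcal S$ has such a
deviation is at most
\[
2\exp\Big(50\ell k^2-\frac{rk^2}{16\ell^4}\Big),
\]
which tends to $0$ when $L$ is large. Replacing an arbitrary pair $T,T'$ by
$\widetilde T,\widetilde T'$ changes the inner product by at most $18L^{-2}$ and
$\kappa$ by at most $2L^{-2}$. Finally, $qk'/k\to1$.
\end{proof}

\begin{lemma}\label{lock}
Fix an expanding pair $e$ in $M_k$ and a unitary $u\in U_k$. With high
probability, uniformly in $e$ and $u$, a random key locks $(e_1,e_2,u,v)$ for
some $v\in U_k$.
\end{lemma}

\begin{proof}
Condition on matrices $g_i$ which have norm at most $3$ and satisfy the conclusion
of Lemma \ref{JL}. Then for all $T,T'$,
\begin{equation}\label{pm}
\Big|\,|f(T)\pm f(T')|^2-2\big(1\pm\kappa(T,T')\big)\Big|\le4\ell^{-2}.
\end{equation}
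For fixed $x$ the variable $\langle x,y\rangle$ is a centered Gaussian of
variance $|x|^2/(2k^2)$. Hence if $F$ is a set of at most $\exp(sk^2)$ vectors of
norm at most $b$, chosen independently of $y$, then
\begin{equation}\label{union}
\mathbb P\Big(\max_{x\in F}\langle x,y\rangle>b\sqrt{s+1}\Big)\le\exp(-k^2).
\end{equation}
Write $\mathcal E=\mathcal E_K$ and $\theta=\sqrt{\ell/5}$.

\smallskip
\emph{Step 1: there is a high peak.}
By Lemma \ref{pack} there is an $L^{-1/4}$-separated set $\mathcal V\subset U_k$
with exactly $\lceil\exp(\theta^2k^2)\rceil$ elements. Let
$\Omega=\{(e_1,e_2,u,v):v\in\mathcal V\}$. If $T,T'\in\Omega$ have last entries
$v\ne v'$, then \eqref{align} gives $|v-v'|_2\le5\Delta(T,T')$. By Lemma
\ref{words},
\[
\kappa(T,T')\le\exp(-\sqrt L/260^2)\le\ell^{-2},
\]
and so $|f(T)-f(T')|^2\ge2-6\ell^{-2}$ by \eqref{pm}. Compare
$(\mathcal E(T))_{T\in\Omega}$ with independent Gaussians of variance
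$(1-3\ell^{-2})/(2k^2)$. The Sudakov--Fernique inequality gives
\[
\mathbb E\max_{T\in\Omega}\mathcal E(T)\ge(1-o(1))\sqrt{1-3\ell^{-2}}\;\theta .
\]
The maximum is a $3$-Lipschitz function of $y$, so its variance is at most
$9/(2k^2)$. Thus with high probability
\begin{equation}\label{peak}
\max_{T\in\Omega}\mathcal E(T)\ge0.99\,\theta .
\end{equation}

\emph{Step 2: the energy is nearly constant at a slightly finer scale.}
Put $\eta=1/(\ell\sqrt L)$. If $D(T',T'')\le\eta$, then Lemma \ref{words} and
\eqref{pm} give $|f(T')-f(T'')|^2\le5\ell^{-2}$. By \eqref{round},
$|f(\widetilde T')-f(\widetilde T'')|\le3/\ell$. Apply \eqref{union} to all
differences of norm at most $3/\ell$ between points of $f(\mathcal S)$, and use
\eqref{round} again. With high probability,
\begin{equation}\label{cont}
|\mathcal E(T')-\mathcal E(T'')|\le\frac{3\sqrt{50\ell+1}}{\ell}
+\frac{18\sqrt r}{L^2}\le1\qquad\text{whenever }D(T',T'')\le\eta .
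\end{equation}

\emph{Step 3: a point and its surroundings cannot both be high.}
For $T\in\Omega$ let $\mathcal A_0(T)$ be a maximal $\eta$-separated subset of
$\mathcal A(T)$ for the metric $D$. Since $\rho_2/\eta=\ell^3$, it has at most
$(1+2\ell^3)^{8k^2}$ elements. For $T''\in\mathcal A_0(T)$, Lemma \ref{words} gives
$\kappa(T,T'')\le\exp(-\ell^2/52^2)\le\ell^{-2}$, and so
$|f(T)+f(T'')|^2\le2+6\ell^{-2}$. The number of such pairs $(T,T'')$ is at most
$\exp(sk^2)$ with $s=\theta^2+1+8\log(1+2\ell^3)$. Now $(s+1)/\theta^2\to1$ as
$L\to\infty$, and $\sqrt2<1.42$. So by \eqref{union}, with high probability,
\begin{equation}\label{pair}
\mathcal E(T)+\mathcal E(T'')\le1.42\,\theta
\qquad\text{for all }T\in\Omega,\ T''\in\mathcal A_0(T).
\end{equation}

Let $T$ maximize $\mathcal E$ on $\Omega$. Every $T'\in\mathcal A(T)$ is within
$\eta$ of a point of $\mathcal A_0(T)$. By \eqref{peak}, \eqref{cont} and
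\eqref{pair},
\[
\mathcal E(T')\le0.43\,\theta+1\le\mathcal E(T)-1 .
\]
None of the probability bounds depends on $e$ or $u$.
\end{proof}

\section{Gaps in Microstate Spaces}

A key holds a unitary in place only while the key and the projections $p_w$ stay
nearly fixed. We therefore lock these as well. Each of two keys will lock the
entries of the other. The projections are controlled through two generators of
$M_q$, by a finite dimensional version of a familiar property (T) argument. The
constant in it does not depend on $q$.

\begin{lemma}\label{seed}
Let $Q$ be a unital copy of $M_q$ in a $\mathrm{II}_1$ factor $\mathcal N$, and let
$a$ be a pair which is expanding in $Q$. If $\alpha:Q\to\mathcal N$ is an
embedding with $D(a,\alpha(a))\le t$, then $\alpha=\Ad z$ on $Q$ for a unitary
$z\in\mathcal N$ with $|z-1|_2\le4t$.
\end{lemma}

\begin{proof}
There is a unitary $v$ with $\alpha=\Ad v$ on $Q$, and it satisfies
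$|[a_i,v]|_2\le t$. Let $b$ be its conditional expectation onto
$Q'\cap\mathcal N$. We have $\mathcal N=Q\otimes(Q'\cap\mathcal N)$. Applying
\eqref{exp} to each coefficient of $v$ in an orthonormal basis of
$L^2(Q'\cap\mathcal N)$ gives $|v-b|_2\le2t$. Write $b=v_0|b|$ with $v_0$ a unitary
of $Q'\cap\mathcal N$. As $\|b\|\le1$,
\[
|b-v_0|_2^2=\tau\big((1-|b|)^2\big)\le\tau(1-|b|^2)=|v-b|_2^2 .
\]
Take $z=vv_0^*$.
\end{proof}

\begin{theorem}\label{gap}
For every $n\in\mathbb N$ and $0<\epsilon<1$ there exist $0<\delta<\epsilon$ and
$n',m\in\mathbb N$ with the following property. If $k\ge m$, then every
$X\in U_k^n$ is the initial segment of a tuple $Z\in U_k^{n'}$ such that for all
$Z'\in U_k^{n'}$,
\[
\mu_m(Z,Z')<\frac1m\quad\Longrightarrow\quad
\Delta(Z,Z')\notin[\epsilon\delta,\delta].
\]
\end{theorem}

\begin{proof}
Put $\delta=\rho_2/10$. Choose $L$ so large that Lemma \ref{lock} applies, $M_q$
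contains an expanding pair $a^0$, and
\begin{equation}\label{choice}
\delta<\epsilon,\qquad9\rho_1<\epsilon\delta,\qquad18\sqrt r\,\rho_2<1 .
\end{equation}

We first construct $Z$, for $k$ large and $X\in U_k^n$ arbitrary. Let $e$ be an
expanding pair in $M_k$ and let $a_i=(a_i^0\otimes1)\oplus1$. Take two independent
random keys $K_1$ and $K_2$. A contraction in $M_k$ is the average of two
unitaries, which can be chosen as Borel functions of it. So we may write each
entry of $K_i$ as $\frac32(b+b')$ with $b,b'$ unitary. Let $B_i$ be the resulting
list of $4r$ unitaries. (If $K_i$ violates the norm bound, take all of them to be
$1$.)

Apply Lemma \ref{lock} with the key $K_1$ to each entry $u$ of $(X,a,B_2)$, and
with the key $K_2$ to each entry $u$ of $B_1$. In each case the key is independent
of $u$. There are $n+2+8r$ applications, so all of them succeed with positive
probability once $k$ exceeds a bound independent of $X$. Fix such an outcome. For
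each of these entries $u$ we obtain a unitary $v_u$ such that
$T_u=(e_1,e_2,u,v_u)$ is locked by one of the two keys. Define
\[
Z=\big(X,\ e,\ a,\ B_1,\ B_2,\ (v_u)_u\big).
\]
Its length $n'=2(n+2+8r)+2$ does not depend on $k$, and each of its entries occurs
in some $T_u$.

Suppose that no $m$ has the required property. Then for each large $m$ there are
$k_m\ge m$, a tuple $Z_m$ in $U_{k_m}$ constructed as above, and a tuple $Z_m'$ with
\[
\mu_m(Z_m,Z_m')<1/m,\qquad\epsilon\delta\le\Delta(Z_m,Z_m')\le\delta .
\]
After conjugating $Z_m'$ we may assume $D(Z_m,Z_m')\le\delta$. Pass to
$\mathcal N=\prod_{m\to\omega}M_{k_m}$, keeping the names $Z,e,a,K_i,T_u,p_w$ for
the resulting elements. The pair $e$ is expanding in $\mathcal N$. Energies are
defined in $\mathcal N$ by the same formula, and \eqref{keylip} still holds. The
sequence $(Z_m')$ has the same limiting $*$-moments as $Z$. It therefore defines
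an embedding $\alpha:W^*(Z)\to\mathcal N$ with
\[
D(Z,\alpha(Z))\le\delta,\qquad\Delta(Z,\alpha(Z))\ge\epsilon\delta .
\]

The summand $\mathbb C^{k-qk'}$ disappears in the ultraproduct, and $a^0$ generates
$M_q$ by \eqref{exp}. So $a$ generates a unital copy $Q$ of $M_q$ containing every
$p_w$. By Lemma \ref{seed} we may conjugate $\alpha$ by a unitary within $4\delta$
of $1$ so that it fixes $Q$ pointwise. This leaves $\Delta(Z,\alpha(Z))$ unchanged,
and now $D(Z,\alpha(Z))\le9\delta<\rho_2$.

Fix $u$, and let $K$ be the key which locks $T_u$. Since $\alpha$ preserves the
trace and fixes the $p_w$, we have
$\mathcal E_{\alpha(K)}(\alpha(T_u))=\mathcal E_K(T_u)$. Moreover
$D(K,\alpha(K))\le3\rho_2$. By \eqref{keylip} and \eqref{choice},
\[
\mathcal E_K(\alpha(T_u))\ge\mathcal E_K(T_u)-18\sqrt r\,\rho_2>\mathcal E_K(T_u)-1 .
\]
If $\Delta(T_u,\alpha(T_u))>\rho_1$, then unitary representatives of $\alpha(T_u)$
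would lie in the sets $\mathcal A(T_u)$ for $\omega$-most $m$, and the lock would
contradict this inequality. Hence there is a unitary $z_u\in\mathcal N$ with
\[
D(T_u,z_u\alpha(T_u)z_u^*)\le\rho_1 .
\]

It remains to replace the $z_u$ by a single unitary. Let $z$ be any one of them and
put $c_u=zz_u^*$. All the tuples $T_u$ contain $e$, so
$D(e,c_uec_u^*)\le2\rho_1$. By \eqref{align}, each entry $x$ of $T_u$ satisfies
\[
|z\alpha(x)z^*-x|_2\le|z_u\alpha(x)z_u^*-x|_2+|c_uxc_u^*-x|_2\le9\rho_1 .
\]
Thus $\Delta(Z,\alpha(Z))\le9\rho_1<\epsilon\delta$, a contradiction.
\end{proof}

\section{Rigidity of Pseudomatricial Factors}

The constants in Theorem \ref{gap} do not depend on $k$. This allows us to carry
the gaps over to $\mathrm{II}_1$ factors, where a continuous deformation cannot
cross them. We write $\Emb(M,P)$ for the space of embeddings $M\to P$ with the
topology of pointwise $|\cdot|_2$-convergence.

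\begin{lemma}\label{transfer}
Let $M\subset\mathcal N$ be an elementary inclusion of pseudomatricial
$\mathrm{II}_1$ factors. For every finite tuple $X$ of unitaries of $M$ and every
$\epsilon>0$, there are a finite tuple $Z$ of unitaries of $M$ extending $X$ and
numbers $0<s<t<\epsilon$ such that
\[
\Delta(Z,\alpha(Z))\notin[s,t]\qquad\text{for all }\alpha\in\Emb(M,\mathcal N).
\]
Here $\Delta$ is computed in $\mathcal N$.
\end{lemma}

\begin{proof}
Assume $\epsilon\le1/4$ and take $\delta,n',m$ from Theorem \ref{gap}. Consider the
formula
\[
\psi(Z)=\sup_{Z'}\ \min\Big\{\frac1m-\mu_m(Z,Z'),\ \ \Delta(Z,Z')-\frac\delta4,\ \
\delta-\Delta(Z,Z')\Big\},
\]
where all variables range over unitaries. The theorem gives
$\sup_X\inf_Y\psi(X,Y)\le0$ in $M_k$ for $k\ge m$. By \L o\'s's theorem the same
holds in $M$. So $X$ extends to a tuple $Z$ in $M$ with
$\psi(Z)<\min\{1/m,\delta/4\}$, and $\psi(Z)$ has the same value in $\mathcal N$.
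For $Z'=\alpha(Z)$ we have $\mu_m(Z,Z')=0$, and therefore
$\Delta(Z,Z')\notin[\delta/2,3\delta/4]$.
\end{proof}

\begin{theorem}\label{rigid}
Let $M$ be a separable pseudomatricial $\mathrm{II}_1$ factor, and let $P$ be a von
Neumann algebra with $M\subset P\subset M^\omega$. Then the connected component of
the inclusion in $\Emb(M,P)$ is
\[
\{\Ad u|_M:\ u\text{ a unitary of }P\}.
\]
\end{theorem}

\begin{proof}
Let $\mathcal C$ be this component. It contains the displayed set because the
unitary group of $P$ is connected.

Apply Lemma \ref{transfer} with $\mathcal N=M^\omega$. The function
$\alpha\mapsto\Delta(Z,\alpha(Z))$ is continuous, vanishes at the inclusion, and
omits $[s,t]$. So it is less than $\epsilon$ on $\mathcal C$. As $X$ and $\epsilon$
are arbitrary, each $\alpha\in\mathcal C$ is a pointwise limit of conjugates of the
inclusion by unitaries of $M^\omega$. Since $M$ is separable, the usual diagonal
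argument gives a unitary $u_\alpha\in M^\omega$ with $\alpha=\Ad u_\alpha|_M$.

We must show that $u_\alpha\in P$. Transferring the existence of expanding pairs as
in Lemma \ref{transfer}, we find for each $\eta>0$ unitaries $e_1,e_2\in M$ such
that
\[
|\xi-\tau(\xi)|_2^2\le2\sum_i|[e_i,\xi]|_2^2+\eta
\qquad\text{for all unitaries }\xi\in M^\omega .
\]
In particular $M'\cap M^\omega=\mathbb C$, so $u_\alpha$ is unique up to a scalar.
Fix such a pair $e$ for $\eta=1/4$, and let
$\mathcal C_0=\{\alpha\in\mathcal C:u_\alpha\in P\}$.

Suppose $\alpha\in\mathcal C_0$, $\beta\in\mathcal C$ and
$D(\alpha(e),\beta(e))<1/4$. Then $\xi=u_\alpha^*u_\beta$ satisfies
$|\xi-\tau(\xi)|_2^2\le1/2$, so $\tau(\xi)\ne0$. Hence the conditional expectation
$b$ of $u_\beta$ onto $P$ is nonzero. It satisfies $bx=\beta(x)b$ for $x\in M$, so
$u_\beta^*b$ is a nonzero element of $M'\cap M^\omega=\mathbb C$. Thus
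$\beta\in\mathcal C_0$. This shows that $\mathcal C_0$ is open and closed in
$\mathcal C$. It contains the inclusion, so it equals $\mathcal C$.
\end{proof}

\begin{corollary}\label{cons}
Let $M$ be a separable pseudomatricial $\mathrm{II}_1$ factor.
\begin{enumerate}
\item Let $N$ be a separable algebra which embeds in $M^\omega$, for instance
$L(\mathbb F_\infty)$ or $M$. Every continuous path in $\Emb(M,M*N)$ which starts at
the inclusion consists of conjugations by unitaries of $M*N$.
\item The group $\operatorname{Out}(M)$ is totally disconnected. Every continuous
action of a connected group on $M$ is by inner automorphisms.
\item $M$ is not a free product of two diffuse algebras.
\end{enumerate}
\end{corollary}

\begin{proof}
By a theorem of Popa \cite{Po}, for every separable subalgebra of $M^\omega$ there is
a Haar unitary in $M^\omega$ which is free from it. Conjugating a copy of $N$ by a
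Haar unitary free from $W^*(M,N)$ realizes $M\subset M*N\subset M^\omega$. This gives
(1).

Taking $P=M$ shows that the inner automorphisms form the identity component of
$\operatorname{Aut}(M)$. The quotient of a topological group by its identity component
is totally disconnected, which gives (2).

Suppose $M=N_1*N_2$ with both algebras diffuse. Let $v=\exp(ib)$ be the Haar generator
of the second factor in $P=M*L(\mathbb Z)$, with $b=b^*\in L(\mathbb Z)$. The
embeddings $\alpha_t$ which fix $N_1$ and conjugate $N_2$ by $\exp(itb)$ form a
continuous path. By (1), $\alpha_1=\Ad u$ for a unitary $u\in P$. The relative
commutant of a diffuse free factor is contained in that factor
\cite[Theorem 1.1]{IPP}. So $u\in N_1$ and $v^*u\in N_2$, which is impossible because
$v\notin M$.
\end{proof}

For example, let $G$ be a countable ICC group with a nonzero homomorphism
$\phi:G\to\mathbb R$. The flow $u_g\mapsto\exp(it\phi(g))u_g$ on $L(G)$ is not inner,
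so $L(G)$ is not pseudomatricial. For free groups this is Peterson's theorem
\cite[Theorem 1.2]{P2}.

\section{Total Disconnectedness in Large Dimension}

Theorem \ref{gap} applies to every tuple, and in particular to most tuples. We now
use this to show that rigidity is compatible with large dimension. The dimension can
even be detected on the small components alone.

\begin{definition}
$\Gamma^\epsilon_R(Z;m,k,\gamma)$ is the set of all $A\in\Gamma_R(Z;m,k,\gamma)$ such
that $\Delta(A,A')\le\epsilon$ for every $A'$ in the connected component of $A$ in
$\Gamma_R(Z;m,k,\gamma)$.
\end{definition}

Throughout this section $\mathcal M=\prod_{k\to\omega}M_k$.

\begin{lemma}\label{component}
Let $M\subset\mathcal M$ be an elementary subfactor generated by a finite selfadjoint
tuple $Z$. Represent $Z$ by selfadjoint tuples $Z^{(k)}$ with norms at most $R$. For
each $\epsilon>0$ there is an $m$ such that
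$Z^{(k)}\in\Gamma_R^\epsilon(Z;m,k,1/m)$ for $\omega$-most $k$.
\end{lemma}

\begin{proof}
Write each entry of $Z$ as $R(x+x^*)/2$ with $x$ a unitary of $M$. By Lemma
\ref{transfer} these unitaries extend to a tuple $W$ in $M$ such that
$\Delta(W,\alpha(W))\notin[s,t]$ for all $\alpha\in\Emb(M,\mathcal M)$, where
$0<s<t<\epsilon/R$. Choose a tuple of polynomials $F$ with $D(F(Z),W)<(t-s)/8$, and put
$c=(s+t)/2$. For every $\alpha$, the numbers $\Delta(F(Z),F(\alpha(Z)))$ and
$\Delta(W,\alpha(W))$ differ by less than $(t-s)/4$. Consequently
\begin{equation}\label{trap}
\begin{gathered}
\Delta(F(Z),F(\alpha(Z)))\le c\quad\text{implies}\\
\Delta(F(Z),F(\alpha(Z)))<c\quad\text{and}\quad\Delta(Z,\alpha(Z))<\epsilon .
\end{gathered}
\end{equation}

Put $\phi_k(A)=\Delta(F(Z^{(k)}),F(A))$. We claim that for some $m$ and $\omega$-most
$k$, every $A\in\Gamma_R(Z;m,k,1/m)$ with $\phi_k(A)\le c$ satisfies $\phi_k(A)<c$ and
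$\Delta(Z^{(k)},A)\le\epsilon$. Otherwise we could choose counterexamples $A^{(k)}$ for
$\omega$-most $k$, with parameters $m(k)$ tending to infinity along $\omega$. They would
represent $\alpha(Z)$ for an embedding $\alpha$ which violates \eqref{trap}.

For this $m$ and $\omega$-most $k$, the set $\{\phi_k<c\}$ is open and closed in
$\Gamma_R(Z;m,k,1/m)$ and contains $Z^{(k)}$. So it contains the whole component of
$Z^{(k)}$.
\end{proof}

\begin{theorem}\label{large}
There is a separable elementary subfactor $M\subset\mathcal M$, containing a free
semicircular sequence $s_1,s_2,\ldots$, with the following property. Let
$Z=(s_1,\ldots,s_n,z_1,\ldots,z_p)$ be a selfadjoint tuple in $M$, and let $R>3$ be an
integer larger than the norms of its entries.
\begin{enumerate}
\item $\mathbb H(Z)\ge n$.
\item If $Z$ generates $M$, then for every $\epsilon>0$, all sufficiently large $m$, all
sufficiently small $\gamma$ and every $\eta>0$,
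\[
\limsup_{k\to\infty}k^{-2}\log H_\eta^{nk^2}\big(\Gamma^\epsilon_R(Z;m,k,\gamma)\big)
\ge-n\log2 .
\]
\end{enumerate}
Moreover $h(M)=\infty$.
\end{theorem}

\begin{proof}
Let $\nu_k$ be the law of an infinite sequence of independent $k\times k$ GUE matrices,
regarded as an outer measure. A \emph{test} is a sequence of sets
$E_k\subset(M_k^{sa})^{\mathbb N}$. Call it \emph{negligible} if
$\lim_\omega\nu_k(E_k)=0$. Given countably many negligible tests $E^1,E^2,\ldots$,
there are points $S^{(k)}$ which avoid each of them for $\omega$-most $k$. Indeed, let
$j(k)\le k$ be the largest $j\ge0$ with $\nu_k(E_k^1\cup\cdots\cup E_k^j)<1$, and choose
$S^{(k)}$ outside this union. Then $j(k)\to\infty$ along $\omega$.

We apply this to the negligible members of the following countable family. First, take
the tests which say that a given coordinate has norm greater than $3$, or that a given
moment differs from its free semicircular value by more than a given positive rational.
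These are negligible, the latter by Voiculescu's asymptotic freeness theorem \cite{V1}.

Second, call a finite list $O$ of strict rational bounds on the real and imaginary parts
of moments of $n+p$ variables a \emph{box}. Let $\Gamma_R(O,k)$ be the set of selfadjoint
tuples with norms at most $R$ which satisfy these bounds. For all $n,p,R\in\mathbb N$,
all rational $\epsilon>0$ and all boxes $O,O'$, take the test $E_k(O,O',R,\epsilon)$
consisting of the sequences whose first $n$ terms extend to a tuple
\[
A\in\Gamma_R(O',k)\cap\Gamma_R(O,k)
\]
whose component in $\Gamma_R(O,k)$ lies within $\Delta$-distance $\epsilon$ of $A$.

The resulting points $S^{(k)}$ define a free semicircular sequence $(s_i)$ in
$\mathcal M$. Let $M$ be a separable elementary subfactor containing it. Given $Z$ as in
the statement, choose representatives $Z^{(k)}$ with norms at most $R$ which begin with
the first $n$ terms of $S^{(k)}$ for $\omega$-most $k$.

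We prove (2), where we may assume that $\epsilon$ is rational. By Lemma \ref{component}
there is a box $O$, satisfied by $Z$, such that for $\omega$-most $k$ the component of
$Z^{(k)}$ in $\Gamma_R(O,k)$ lies within $\Delta$-distance $\epsilon$ of $Z^{(k)}$. For
$m$ large and $\gamma$ small there is a box $O'$, satisfied by $Z$, with
\[
\Gamma_R(O',k)\subset\Gamma_R(Z;m,k,\gamma)\subset\Gamma_R(O,k)\qquad\text{for all }k.
\]
Then $S^{(k)}\in E_k(O,O',R,\epsilon)$ for $\omega$-most $k$, so this test is not
negligible. Every tuple $A$ in the definition of the test belongs to
$\Gamma_R^\epsilon(Z;m,k,\gamma)$. Hence there is a $\beta>0$ such that, for
$\omega$-most $k$, the projection of $\Gamma_R^\epsilon(Z;m,k,\gamma)$ onto the first $n$
coordinates has GUE outer measure at least $\beta$. By \eqref{ball}, a set of diameter $t$
projects to a set of measure at most $(2t)^{nk^2}$. So every countable cover
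$(\theta_i)$ of $\Gamma_R^\epsilon(Z;m,k,\gamma)$ satisfies
\[
\sum_i(\operatorname{diam}\theta_i)^{nk^2}\ge\beta\,2^{-nk^2},
\]
which proves (2).

If $\epsilon=2R$, the condition on components is vacuous and Lemma \ref{component} is not
needed. So for every $Z$ as in the statement, generating or not, and all $m$ and $\gamma$,
the projection of $\Gamma_R(Z;m,k,\gamma)$ onto the first $n$ coordinates has measure
bounded below along $\omega$. As above $\mathbb H^n(Z)\ge-n\log2$, which proves (1).

Finally take $n=3$ and $R=4$, rescaling the $z_j$ to be contractions. For $0<t<1$ the group
$U_k$ has a $(t/4)$-net in operator norm with at most $(9/t)^{2k^2}$ elements. So the set of
triples within $\Delta$-distance $t$ of a given triple of norm at most $4$ is covered by
that many $D$-balls of radius $3t$. By \eqref{ball} it has GUE measure at most
$(9/t)^{2k^2}(6t)^{3k^2}=(Ct)^{k^2}$, with $C$ an absolute constant. At least
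$\beta(Ct)^{-k^2}$ such sets are therefore needed to cover the microstates of
$(s_1,s_2,s_3)$ in the presence of any $z_1,\ldots,z_p\in M$. By the description of $h$
through covering numbers modulo unitary conjugation \cite{H}, letting $t\to0$ gives
$h(M)=\infty$.
\end{proof}

Every separable $\mathrm{II}_1$ factor is generated by two selfadjoint elements
\cite{O2}. Taking these as $z_1,z_2$ gives tuples to which both parts of Theorem
\ref{large} apply. This is our only use of \cite{O2}, and it is needed only for the
last sentence of the following corollary.

\begin{corollary}
There is a separable $\mathrm{II}_1$ factor $M$ which is not strongly $1$-bounded,
although every continuous deformation of $M$ inside $M^\omega$ or
$M*L(\mathbb F_\infty)$ is inner. For every $n$ it has a generating tuple $Z$ of $n+2$
selfadjoint elements with $\delta_0(Z)\ge\mathbb H(Z)\ge n$.
\end{corollary}

\end{document}
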